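\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts, amsthm, url}

\newcommand{\fhi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ipr}[2]{\left\langle #1, #2 \right\rangle}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\card}[1]{\lvert#1\rvert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Dimension-free incidence theorems]{Dimension-free incidence theorems for matrices and division rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the following Szemer\'edi-Trotter type theorems for planes with noncommuting coordinates.
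All implied constants are absolute, and the main argument uses only linear algebra and calculus.
\begin{enumerate}
\item Take $m$ subspaces of dimension $k$ in $\C^{3k}$, any two meeting trivially, and $n$ subspaces of dimension $2k$, any two spanning $\C^{3k}$.
Then there are $O((mn)^{2/3}\log(mn)+m+n)$ containments between the two families.
\item The same bound holds for the incidences between $m$ points and $n$ lines in the plane over any division ring of characteristic $0$ that has finite dimension over its centre.
It also holds over many infinite-dimensional division rings, including the Weyl skew fields and the free skew fields in characteristic $0$.
\item Let $A$ be a set of $N\geq 2$ complex $k\times k$ matrices with invertible pairwise differences.
Then $\card{A+A}\cdot\card{AA}=\Omega(N^{5/2}/\log^{3/2}N)$.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}
The Szemer\'edi-Trotter theorem \cite{ST} bounds the number of incidences between $m$ points and $n$ lines in the real plane by $O((mn)^{2/3}+m+n)$, and integer grids show that this is best possible.
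T\'oth \cite{Toth} and Zahl \cite{Zahl} proved the same bound over $\C$.
Lewko \cite{Lewko} recently found a proof that works over every commutative field, with an extra term in positive characteristic (see also \cite{MX}).

Less is known when the coordinates do not commute.
Solymosi and Swanepoel \cite{SS} asked how the Sylvester-Gallai theorem depends on the underlying field, and proved a version over the quaternions in which the bound is the kissing number of $\R^4$.
Solymosi and Tao \cite{STao} showed that $m$ points and $n$ real $k$-flats, any two of which share at most one point, have at most $A_{\eps,k}\,m^{2/3+\eps}n^{2/3}+\frac32(m+n)$ incidences.
This applies to lines over the quaternions and other finite-dimensional division algebras of characteristic $0$.
Both arguments depend on the dimension of the algebra, and neither gives anything when it is infinite.

In this paper we remove the dependence on the dimension, and lose only one logarithm against the real plane.
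Put
\[ \Phi(m,n)=C\,(mn)^{2/3}\log\Bigl(2+\min\Bigl\{\frac{m^2}{n},\frac{n^2}{m}\Bigr\}\Bigr)+m+n,\qquad C=50000. \]
Our first theorem concerns the projective plane over the ring of $k\times k$ matrices.

\begin{theorem}\label{subspaces}
Let $P$ be a set of $m$ subspaces of dimension $k$ in $\C^{3k}$, any two of which meet in $\{0\}$.
Let $L$ be a set of $n$ subspaces of dimension $2k$, any two of which span $\C^{3k}$.
Then at most $\Phi(m,n)$ pairs $(U,W)\in P\times L$ satisfy $U\subset W$.
\end{theorem}

The exponents are optimal for every $k$, as one sees by tensoring a grid with $\C^k$.
No such theorem holds for general $k$-flats.
Indeed, represent the $N=q^2+q+1$ points of a projective plane of order $q$ by affinely independent points in real space, and each line by the affine span of its points.
This gives $N$ points and $N$ flats of dimension $q$, any two flats meeting in one point, with more than $N^{3/2}$ incidences.

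Because the bound does not involve $k$, it passes to division rings that are limits of matrix rings.
Call a division ring $D$ of characteristic $0$ \emph{approximable} if for every finite $F\subset D$ and every $\eta>0$ there exist $k\geq1$ and a map $\fhi\colon D\to M_k(\C)$ with $\fhi(1)=\Id$ such that
\[ \rank\bigl(\fhi(x+y)-\fhi(x)-\fhi(y)\bigr)\leq\eta k,\qquad \rank\bigl(\fhi(xy)-\fhi(x)\fhi(y)\bigr)\leq\eta k \]
for all $x,y\in F$.
This is the analogue for rings of the linear soficity of Arzhantseva and P\u{a}unescu \cite{AP}.

\begin{theorem}\label{division}
Let $D$ be an approximable division ring.
Then $m$ points and $n$ lines in $D^2$ have at most $\Phi(m,n)$ incidences.
For each $r\geq2$, the number of lines containing at least $r$ of $m$ given points is
\[ O\Bigl(\frac{m^2\log^3r}{r^3}+\frac mr\Bigr), \]
with an absolute implied constant.
\end{theorem}

The hypothesis holds in the standard examples, by known arguments which we recall at the end of Section~\ref{proofs}.

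\begin{theorem}\label{examples}
The following division rings of characteristic $0$ are approximable:
\begin{enumerate}
\item[(a)] those of finite dimension over their centre;
\item[(b)] the skew fields of fractions of finitely generated domains of subexponential growth over a field, such as the Weyl algebras and the enveloping algebras of finite-dimensional Lie algebras;
\item[(c)] division subrings of ultraproducts of approximable division rings, and in particular the free skew fields.
\end{enumerate}
\end{theorem}

For the quaternions, Theorem~\ref{division} replaces the factor $m^\eps$ of \cite{STao} by a logarithm.
To our knowledge it is the first bound with the Szemer\'edi-Trotter exponents that holds uniformly in case (a), or throughout (b) and (c).
Two questions remain open.
We do not know whether the logarithm can be removed uniformly in $k$, nor whether Theorem~\ref{division} holds over every division ring of characteristic $0$.

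Chang \cite{Chang} initiated the study of sums and products for sets of matrices with invertible differences.
Tao \cite{Tao} proved polynomial growth for such sets, and for subsets of arbitrary division rings away from finite subrings, with unspecified exponents.
The incidence theorem of \cite{STao} gives $\max\{\card{A+A},\card{AA}\}\geq c_{\eps,k}\card{A}^{5/4-\eps}$.
Solymosi and Wong \cite{SW} reached the exponent $4/3$, up to a logarithm, for quaternions and for certain well-conditioned matrices.
The argument of Elekes \cite{Elekes} now gives the exponent $5/4$ with no condition on the size or the conditioning of the matrices.

\begin{theorem}\label{sumproduct}
There is an absolute constant $c>0$ with the following property.
Let $A$ be a set of $N\geq2$ elements of an approximable division ring, or a set of $N\geq 2$ matrices in $M_k(\C)$ such that $a-a'$ is invertible for all distinct $a,a'\in A$.
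Then
\[ \card{A+A}\cdot\card{AA}\geq c\,\frac{N^{5/2}}{\log^{3/2}N}. \]
\end{theorem}

The proof of the incidence bound uses no cell decomposition, crossing numbers or polynomial method.
It has two steps.
First, for any well spread probability distribution on the incidences, there are functions of the point and of the line with correlation about $1/2$.
They are orthogonal projections, taken in an inner product that balances the distribution.
Second, we maximise a weighted incidence count, and use these functions to perturb the maximiser.
The exponent $2/3$ appears as $1/(1+\frac12)$.

The balancing inner product is due in various forms to Barthe \cite{Barthe}, Forster \cite{Forster} and Klyachko \cite{Klyachko}.
Scalings of this kind were applied to Sylvester-Gallai problems for subspaces by Dvir and Hu \cite{DH} and by Dvir, Garg, Oliveira and Solymosi \cite{DGOS}.
Our first step is close to the second moment computations by which de Borbon and Panov \cite{dBP} and Kroeker and Lund \cite{KL} obtain inequalities of Hirzebruch type over $\C$.
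The second step borrows from analysis.
Testing a second variation against balanced coordinate functions goes back to Hersch \cite{Hersch}, and was used for sharp integral inequalities by Frank and Lieb \cite{FL}.
The relation between correlation and exponents is the one familiar from hypercontractivity \cite{AG}.

\section{Proofs}\label{proofs}
A \emph{configuration} consists of a finite set $P$ of points, a finite set $L$ of lines, and a set $I\subset P\times L$ of incidences.
We write $p\in\ell$ for $(p,\ell)\in I$.
For $\sigma>0$, a \emph{$\sigma$-representation} of the configuration is a nonzero finite-dimensional complex vector space $V$, together with subspaces $U_p$ ($p\in P$) and $W_\ell$ ($\ell\in L$), such that
\begin{enumerate}
\item[(R1)] $U_p\subset W_\ell$ whenever $p\in\ell$;
\item[(R2)] $U_p\cap U_q=\{0\}$ whenever $p$ and $q$ are distinct points on a common line;
\item[(R3)] $W_\ell\cap W_{\ell'}=U_p$ whenever $\ell$ and $\ell'$ are distinct lines through $p$;
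\item[(R4)] $\dim U_p\geq\sigma\dim V$ for all $p$.
\end{enumerate}
The configuration is \emph{representable} if it has a $\sigma$-representation for every $\sigma\in(0,1/3)$.
This property survives the deletion of points and lines.
By (R2)--(R4), two distinct lines of a representable configuration have at most one common point.

The first lemma is the known balancing statement.
We include its short proof.

\begin{lemma}\label{balance}
Let $(U_p)$ be a finite family of subspaces of $V=\C^v$, let $\mu_p\geq0$, and put $\sigma=v^{-1}\sum_p\mu_p\dim U_p$.
Suppose that
\[ \sum_p\mu_p\dim(U_p\cap X)<\sigma\dim X \]
for every subspace $X$ other than $\{0\}$ and $V$.
Then $V$ has an inner product for which the orthogonal projections $\Pi_p$ onto $U_p$ satisfy $\sum_p\mu_p\Pi_p=\sigma\,\Id$.
\end{lemma}

\begin{proof}
Let $Y_p$ be a matrix whose columns form an orthonormal basis of $U_p$.
On the positive definite matrices $A$ of determinant $1$, consider
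\[ \Psi(A)=\sum_p\mu_p\log\det(Y_p^*AY_p). \]
We claim that $\Psi$ attains its infimum.
If not, there is a minimising sequence of matrices $A$ whose eigenvalues $\lambda_1\geq\dots\geq\lambda_v$ satisfy $\lambda_1/\lambda_v\to\infty$, and whose corresponding orthonormal eigenbases converge to a basis $e_1,\dots,e_v$.
Let $X_j$ be the span of $e_{j+1},\dots,e_v$.
Written in the limit basis, the first $j$ rows of $Y_p$ have rank
\[ \rho_{pj}=\dim U_p-\dim(U_p\cap X_j). \]
Choosing rows greedily, we obtain a nonzero maximal minor of $Y_p$ that uses exactly $\rho_{pj}$ of the first $j$ rows, for every $j$.
The same minor in the eigenbasis of $A$ is eventually bounded away from $0$.
The Cauchy-Binet formula therefore gives
\[ \log\det(Y_p^*AY_p)\geq\dim U_p\cdot\log\lambda_v+\sum_{j<v}\rho_{pj}\log\frac{\lambda_j}{\lambda_{j+1}}-O(1) \]
along the sequence.
By hypothesis there is $\gamma>0$ with $\sum_p\mu_p\rho_{pj}\geq\sigma j+\gamma$ for $1\leq j<v$.
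Since $v\log\lambda_v+\sum_{j<v}j\log(\lambda_j/\lambda_{j+1})=\log\det A=0$, it follows that $\Psi(A)\geq\gamma\log(\lambda_1/\lambda_v)-O(1)$.
This tends to infinity, a contradiction.

A change of coordinates of determinant $1$ alters $\Psi$ only by an additive constant, so we may assume that the minimum is at $\Id$.
For each traceless Hermitian $H$, the derivative of $\Psi(e^{tH})$ at $t=0$ is $\tr(H\sum_p\mu_p\Pi_p)$, and it must vanish.
Thus $\sum_p\mu_p\Pi_p$ is a scalar, which its trace shows to be $\sigma$.
\end{proof}

For a probability distribution $\mu$ on $I$, put
\[ \delta_1=\sum_{p\in P}\max_{\ell\ni p}\mu(p,\ell),\qquad \delta_2=\sum_{\ell\in L}\max_{p\in\ell}\mu(p,\ell),\qquad \delta=\delta_1+\delta_2, \]
where an empty maximum is $0$.
Then $0<\delta_1,\delta_2\leq1$.
We write $\E$ for the expectation over an incidence $(p,\ell)$ with distribution $\mu$.

\begin{lemma}\label{correlation}
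Let $\mu$ be a probability distribution on the incidences of a representable configuration.
Then there are maps $f$ on $P$ and $g$ on $L$, with values in the unit ball of a real Euclidean space, such that $\E f(p)=\E g(\ell)=0$ and
\[ \E\abs{f(p)}^2\leq\tfrac29+\delta,\qquad \E\abs{g(\ell)}^2\leq\tfrac29+\delta,\qquad \E\ipr{f(p)}{g(\ell)}\geq\tfrac19-\delta. \]
\end{lemma}

\begin{proof}
Start with a $(\frac13-\frac14\delta_1)$-representation.
Among the nonzero subspaces $X\subset V$ that maximise $\E\dim(U_p\cap X)/\dim X$, choose one of least dimension.
Replace $V$, $U_p$ and $W_\ell$ by their intersections with $X$.
Conditions (R1)--(R3) still hold, and now Lemma~\ref{balance} applies, with $\mu_p=\sum_{\ell\ni p}\mu(p,\ell)$.
Put
\[ u_p=\frac{\dim U_p}{\dim V},\qquad w_\ell=\frac{\dim W_\ell}{\dim V},\qquad \sigma=\E u_p,\qquad \omega=\E w_\ell. \]
By the choice of $X$ we have $\sigma\geq\frac13-\frac14\delta_1$.

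If $\ell$ and $\ell'$ are distinct lines through $p$, then $w_\ell+w_{\ell'}\leq1+u_p$ by (R3).
So $2w_\ell\leq1+u_p$ for all lines through $p$ with at most one exception, for which $2w_\ell\leq 2+u_p$.
Likewise, by (R1) and (R2), $2u_p\leq w_\ell$ for all points on $\ell$ with at most one exception, for which $2u_p\leq w_\ell+1$.
Taking expectations gives
\[ 2\omega\leq1+\sigma+\delta_1,\qquad 2\sigma\leq\omega+\delta_2. \]
These imply $3\sigma\leq1+\delta_1+2\delta_2$ and $3\omega\leq2+2\delta_1+\delta_2$.
Together with the lower bound on $\sigma$ and with $\omega\geq2\sigma-\delta_2$, they yield
\begin{equation}\label{thirds}
\abs{\sigma-\tfrac13}\leq\delta,\qquad\abs{\omega-\tfrac23}\leq\delta.
\end{equation}

Give $V$ the inner product of Lemma~\ref{balance}, and let $\Pi_p$ and $Q_\ell$ be the orthogonal projections onto $U_p$ and $W_\ell$.
Our Euclidean space is the space of Hermitian operators on $V$, with $\ipr{A}{B}=\tr(AB)/\dim V$.
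Define
\[ f(p)=\Pi_p-\sigma\,\Id,\qquad g(\ell)=Q_\ell-\E Q_\ell. \]
Both have mean $0$.
Both have operator norm at most $1$, and so lie in the unit ball.
We have $\E\abs{f}^2=\sigma(1-\sigma)$.
Since $\abs{\E Q_\ell}\geq\ipr{\E Q_\ell}{\Id}=\omega$, we have $\E\abs{g}^2=\omega-\abs{\E Q_\ell}^2\leq\omega(1-\omega)$.
Finally, $Q_\ell\Pi_p=\Pi_p$ whenever $p\in\ell$, and $\E f=0$, so
\[ \E\ipr{f}{g}=\E\ipr{\Pi_p-\sigma\,\Id}{Q_\ell}=\sigma(1-\omega). \]
The three estimates now follow from \eqref{thirds} and $0\leq\sigma,\omega\leq1$.
\end{proof}

We next attach weights $a_p\geq0$ to the points and $b_\ell\geq0$ to the lines.
The plain count $\sum_{p\in\ell}a_pb_\ell$ is large for a single line with many points, and for a single point on many lines.
We modify it so that these examples contribute nothing.
For an incidence with $a_pb_\ell>0$, put
\[ x_{p\ell}=\frac{b_\ell^2}{\sum_{\ell'\ni p}b_{\ell'}^2},\qquad y_{p\ell}=\frac{a_p^2}{\sum_{q\in\ell}a_q^2},\qquad J_{p\ell}=a_pb_\ell(1-x_{p\ell})(1-y_{p\ell}). \]
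Put $J_{p\ell}=0$ if $a_pb_\ell=0$, and let $J(a,b)=\sum_{(p,\ell)\in I}J_{p\ell}$.
The function $J$ is continuous, and homogeneous of degree $1$ in each of $a$ and $b$.

\begin{lemma}\label{weighted}
Let $s,t\in[1,2]$ satisfy
\[ \eps:=3-s-t>0,\qquad\frac1s+\frac1{2t}\geq1,\qquad\frac1t+\frac1{2s}\geq1. \]
Then in every representable configuration, and for all nonnegative weights,
\[ J(a,b)\leq\frac{1000}{\eps}\,\norm{a}_s\norm{b}_t. \]
\end{lemma}

\begin{proof}
Let $M$ be the maximum of $J$ subject to $\norm{a}_s=\norm{b}_t=1$, and fix weights that attain it.
We may assume that $M>0$.
After deleting the points and lines of weight $0$, we may also assume that all weights are positive.
Consider the probability distribution $\mu(p,\ell)=J_{p\ell}/M$, with $\delta_1$, $\delta_2$ and $\delta$ as above.
We show that $\delta\leq2/M$, and then that $\delta\geq 2\eps/963$.
Together these give $M\leq963/\eps$.

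\emph{The upper bound on $\delta$.}
For $p\in P$ put
\[ \Delta_p=\Bigl(\sum_{\ell,\ell'\ni p,\ \ell\neq\ell'}b_\ell^tb_{\ell'}^t\Bigr)^{1/(2t)}. \]
Fix $\ell\ni p$, and let $\rho$ be the $2$-norm of the weights of the other lines through $p$.
As $t\leq2$, this is at most their $t$-norm.
Hence
\[ b_\ell(1-x_{p\ell})=\frac{b_\ell\rho^2}{b_\ell^2+\rho^2}\leq\min\{b_\ell,\rho\}\leq\sqrt{b_\ell\rho}\leq\Delta_p, \]
and so $J_{p\ell}\leq a_p\Delta_p$.
Two distinct lines have at most one common point, so $\sum_p\Delta_p^{2t}\leq(\sum_\ell b_\ell^t)^2=1$.
Since $1/s+1/(2t)\geq1$, H\"older's inequality gives
\[ M\delta_1\leq\sum_pa_p\Delta_p\leq\norm{a}_s\norm{\Delta}_{2t}\leq1. \]
In the same way $M\delta_2\leq1$.
Thus $\delta\leq2/M$.

\emph{The derivatives of $J$.}
We use the variables $z_p=\log a_p$ and $z_\ell=\log b_\ell$, and write $e_p$, $e_\ell$ for the standard basis of $\R^{P\cup L}$.
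For a vector or a matrix, $\norm{\cdot}_1$ denotes the sum of the absolute values of all its entries.
Fix an incidence $(p,\ell)$, and abbreviate $x=x_{p\ell}$ and $y=y_{p\ell}$.
Let $\pi=\sum_{\ell'\ni p}x_{p\ell'}e_{\ell'}$, which is a probability vector.
Then
\[ \nabla x=2x(e_\ell-\pi),\qquad \nabla^2x=4x\bigl((e_\ell-\pi)(e_\ell-\pi)^{T}-(\diag\pi-\pi\pi^{T})\bigr). \]
Here $\norm{e_\ell-\pi}_1=2(1-x)$ and $\norm{\diag\pi-\pi\pi^T}_1=2(1-\sum_i\pi_i^2)\leq4(1-x)$.
Therefore
\[ \norm{\nabla x}_1=4x(1-x),\qquad\norm{\nabla^2x}_1\leq32x(1-x), \]
and the same holds for $y$.
For $\kappa=(1-x)(1-y)$, the product rule now gives
\[ \norm{\nabla\kappa}_1\leq4\kappa(x+y),\qquad\norm{\nabla^2\kappa}_1\leq32\kappa(x+y)+32\kappa xy\leq48\kappa(x+y). \]
Put $\chi=e_p+e_\ell$.
Since $J_{p\ell}=e^{z_p+z_\ell}\kappa$, we obtain
\begin{align*}
\norm{\nabla J_{p\ell}-J_{p\ell}\,\chi}_1&\leq4J_{p\ell}(x+y),\\
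\norm{\nabla^2J_{p\ell}-J_{p\ell}\,\chi\chi^T}_1&\leq64J_{p\ell}(x+y).
\end{align*}
Because $\sum_{\ell\ni p}x_{p\ell}=1$ for each $p$ on some line, we have $\E x_{p\ell}\leq\delta_1$.
Similarly $\E y_{p\ell}\leq\delta_2$.
Summing over all incidences, we find that at the maximiser
\begin{equation}\label{derivatives}
\Bigl\lVert\frac{\nabla J}{J}-\E\chi\Bigr\rVert_1\leq4\delta,\qquad\Bigl\lVert\frac{\nabla^2J}{J}-\E\chi\chi^T\Bigr\rVert_1\leq64\delta.
\end{equation}

\emph{The lower bound on $\delta$.}
By homogeneity, our weights maximise the smooth function $\log J-\log\norm{a}_s-\log\norm{b}_t$ of $z\in\R^{P\cup L}$.
Put $\alpha=\sum_pa_p^se_p$ and $\beta=\sum_\ell b_\ell^te_\ell$.
At the maximiser, $\log\norm{a}_s$ has gradient $\alpha$ and Hessian $s(\diag\alpha-\alpha\alpha^T)$, and similarly for $\log\norm{b}_t$.
The first derivative test gives $\nabla J/J=\alpha+\beta$.
The second derivative test gives, after we discard the negative semidefinite terms $-s\alpha\alpha^T$ and $-t\beta\beta^T$ from the right side,
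\begin{equation}\label{hessian}
\frac{\nabla^2J}{J}\preceq(\alpha+\beta)(\alpha+\beta)^T+s\diag\alpha+t\diag\beta
\end{equation}
as quadratic forms.

Take $f$ and $g$ from Lemma~\ref{correlation}, and let $h$ be the function on $P\cup L$ that equals $f$ on $P$ and $g$ on $L$.
Evaluate \eqref{hessian} on each coordinate of $h$ in an orthonormal basis, and add the results.
This replaces a matrix $(B_{ij})$ by $\sum_{i,j}B_{ij}\ipr{h(i)}{h(j)}$, where $\abs{\ipr{h(i)}{h(j)}}\leq1$.
By \eqref{derivatives}, the left side becomes at least $\E\abs{f+g}^2-64\delta$.
Also by \eqref{derivatives}, we have $\norm{\alpha+\beta-\E\chi}_1\leq4\delta$.
Since $\E(f+g)=0$, the first term on the right becomes at most $16\delta^2\leq32\delta$.
The other two become at most $s\,\E\abs{f}^2+t\,\E\abs{g}^2+8\delta$.
Hence
\[ 2\,\E\ipr{f}{g}-(s-1)\E\abs{f}^2-(t-1)\E\abs{g}^2\leq104\delta. \]
By Lemma~\ref{correlation}, the left side of this inequality is at least
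\[ \tfrac29-2\delta-(1-\eps)\bigl(\tfrac29+\delta\bigr)\geq\tfrac29\eps-3\delta. \]
Thus $2\eps\leq963\delta$, as required.
\end{proof}

\begin{lemma}\label{count}
A representable configuration with $m\geq1$ points and $n\geq1$ lines has at most $\Phi(m,n)$ incidences.
If each of its lines has at least $r\geq2$ points, then
\[ n\leq\max\Bigl\{\frac{(16C)^3m^2\log^3r}{r^3},\ \frac{4m}{r}\Bigr\}. \]
\end{lemma}

\begin{proof}
Give every point and line the weight $1$.
If $d_p$ and $d_\ell$ are the numbers of incidences at $p$ and at $\ell$, then
\[ J=\sum_{(p,\ell)\in I}\Bigl(1-\frac1{d_p}\Bigr)\Bigl(1-\frac1{d_\ell}\Bigr)\geq\card{I}-m-n. \]
For $0<\theta\leq1/12$, define $s$ and $t$ by $1/s=\frac23-\theta$ and $1/t=\frac23+2\theta$.
Then $s,t\in[1,2]$, $1/s+1/(2t)=1$, $1/t+1/(2s)>1$, and
\[ 3-s-t=\frac{9\theta(1-6\theta)}{4+6\theta-18\theta^2}\geq\theta. \]
Lemma~\ref{weighted} gives
\[ \card{I}\leq\frac{1000}{\theta}\,(mn)^{2/3}\Bigl(\frac{n^2}{m}\Bigr)^{\theta}+m+n. \]
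Choose $1/\theta=12+\log(2+n^2/m)$.
Then $(n^2/m)^\theta\leq e$ and $1000e/\theta\leq C\log(2+n^2/m)$.
Interchanging $s$ and $t$ gives the same bound with $m^2/n$ in place of $n^2/m$.
Hence $\card{I}\leq\Phi(m,n)$.

Now suppose that each line has at least $r\geq2$ points and that $n>4m/r$.
Then $\card{I}-m-n\geq rn/4$.
With $Z=m^2/n$, the first part gives $r\leq4CZ^{1/3}\log(2+Z)$.
Either $Z\geq r^3$ or $\log(2+Z)\leq4\log r$, and in both cases $Z\geq r^3/(16C\log r)^3$.
\end{proof}

The logarithm comes from the need to keep $s+t$ strictly below $3$.
The complex numbers enter only through the orthogonal projections of Lemmas~\ref{balance} and~\ref{correlation}.
Finite projective planes show that some such input is necessary.

\begin{proof}[Proof of Theorem~\ref{subspaces}]
Two distinct members of $L$ meet in a subspace of dimension $k$.
So if both contain $U\in P$, their intersection is $U$.
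The given subspaces thus form a $\frac13$-representation of the containment relation, and Lemma~\ref{count} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{division}]
By Lemma~\ref{count} it suffices to show that every finite configuration of points and lines in $D^2$ is representable.
We regard $D^2$ as a left vector space.
After a shear $(x,y)\mapsto(x+jy,y)$ with a suitable integer $j$, each of our lines has an equation $y=x\lambda+c$.
Then distinct points on a line have different first coordinates, and distinct lines through a point have different slopes $\lambda$.

Let $F$ contain all these coordinates and coefficients, together with their pairwise products, their differences, and the inverses of the nonzero differences.
Given $\eta>0$, take $k$ and $\fhi$ as in the definition of approximability.
If $z$ and $z'$ are distinct coordinates or distinct slopes, then $\fhi(z)-\fhi(z')$ differs from $\fhi(z-z')$ by a matrix of rank at most $\eta k$.
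Moreover $\fhi(z-z')\fhi((z-z')^{-1})$ differs from $\Id$ by a matrix of rank at most $\eta k$.
Thus
\begin{equation}\label{nearly}
\rank\bigl(\fhi(z)-\fhi(z')\bigr)\geq k-2\eta k.
\end{equation}

Let $V=(\C^k)^3$, with the elements of $\C^k$ written as rows.
To the point $p=(x,y)$ and the line $\ell$ with equation $y=x\lambda+c$ we assign
\begin{align*}
U_p&=\{(\xi,\ \xi\fhi(x),\ \xi\fhi(y)):\xi\in\C^k\},\\
W_\ell&=\{(\xi,\ \zeta,\ \zeta\fhi(\lambda)+\xi\fhi(c)):\xi,\zeta\in\C^k\}.
\end{align*}
If $p\in\ell$, then $\fhi(y)-\fhi(x)\fhi(\lambda)-\fhi(c)$ has rank at most $2\eta k$, so $U_p\cap W_\ell$ has codimension at most $2\eta k$ in $U_p$.
By \eqref{nearly}, $\dim(U_p\cap U_q)\leq2\eta k$ for distinct points on a line, and $\dim(W_\ell\cap W_{\ell'})\leq k+2\eta k$ for distinct lines through a point.

It remains to remove these small errors.
Implied constants in the rest of this proof depend on the configuration, but not on $\eta$ or $k$.
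First replace $U_p$ by its intersection with all $W_\ell$ such that $\ell\ni p$.
Now (R1) holds, and $\dim U_p\geq k-O(\eta k)$.
For each pair of distinct points $p,q$ on a line, choose a complement $X$ of $U_p\cap U_q$ in $V$.
For each pair of distinct lines $\ell,\ell'$ through a point $p$, choose a subspace $X$ with $X\cap W_\ell\cap W_{\ell'}=U_p$ and with codimension $\dim(W_\ell\cap W_{\ell'})-\dim U_p$.
The intersection $V_0$ of all the chosen subspaces has codimension $O(\eta k)$.
The subspaces $U_p\cap V_0$ and $W_\ell\cap V_0$ of $V_0$ satisfy (R1)--(R3), and they satisfy (R4) with $\sigma=\frac13-O(\eta)$.
As $\eta$ was arbitrary, the configuration is representable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sumproduct}]
We use the configuration of Elekes \cite{Elekes}.
Its points are the elements of $(A+A)\times AA$, so that $m=\card{A+A}\cdot\card{AA}$.
For $a\in A$ and $b\in A\setminus\{0\}$ there is a line $\ell_{a,b}$, so that $n\geq N^2/2$.
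We declare $\ell_{a,b}$ to be incident with the $N$ points $(a+d,\,db)$, $d\in A$.

Over a division ring these incidences are realised by the distinct lines $y=(x-a)b$.
The proof of Theorem~\ref{division} shows that the configuration is representable.
For matrices, put
\[ U_{(x,y)}=\{(\xi,\xi x,\xi y):\xi\in\C^k\},\qquad W_{\ell_{a,b}}=\{(\xi,\zeta,(\zeta-\xi a)b):\xi,\zeta\in\C^k\}. \]
Then (R1) is clear, and (R4) holds with $\sigma=1/3$.
The first coordinates of distinct points on a line differ by an invertible matrix $d-d'$, which gives (R2).
Suppose that $\ell_{a,b}$ and $\ell_{a',b'}$ are distinct and share a point $(a+d,db)=(a'+d',d'b')$.
If $b=b'$, then $(d-d')b=0$ with $b\neq0$, which forces $d=d'$ and $a=a'$.
So $b\neq b'$, and $b-b'$ is invertible.
The two subspaces then meet in dimension $k$, which gives (R3).

In both cases Lemma~\ref{count} applies with $r=N$.
It gives $m\geq N^3/8$ or $m^2\geq\frac12N^5/(16C\log N)^3$, and either inequality implies the theorem.
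\end{proof}

\begin{proof}[Proof of Theorem~\ref{examples}]
Let $K$ be a central subfield of $D$.
Suppose that for every finite $F\subset D$ and every $\eta>0$ there is a nonzero finite-dimensional $K$-subspace $S\subset D$ such that
\begin{equation}\label{folner}
\dim(S+Sx)\leq(1+\eta)\dim S\qquad(x\in F).
\end{equation}
This is amenability, as studied for skew fields by Elek \cite{Elek}.
Let $\pi\colon D\to S$ be a $K$-linear projection, and let $\fhi(x)$ be the matrix of the map $\xi\mapsto\pi(\xi x)$ on $S$, acting on rows.
Then $\fhi$ is additive and $\fhi(1)=\Id$.
We have $\xi\fhi(x)\fhi(y)=\xi\fhi(xy)$ whenever $\xi x\in S$, and for $x\in F$ this condition has codimension at most $\eta\dim S$.
The entries of the finitely many relevant matrices generate a field that embeds in $\C$, and the embedding preserves ranks.
So $D$ is approximable.

In case (a), take $K$ to be the centre and $S=D$.
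In case (b), let $R$ be the domain, $K$ its ground field, and $R_j$ the span of the products of at most $j$ generators.
Write the elements of $F$ with a common denominator as $x=b^{-1}a_x$, where $b$ and all $a_x$ lie in some $R_i$.
For $S=R_jb$ we have $\dim S=\dim R_j$ and $S+Sx\subset R_{j+i}$.
By subexponential growth, \eqref{folner} holds for a suitable $j$.

For (c), let $F$ be a finite subset of an ultraproduct, and choose representatives for all elements, with $1$ represented by the constant sequence.
The definition of approximability involves only finitely many sums and products of elements of $F$, and there is a factor in which the representatives respect all of them.
Composing the projection to this factor with a suitable approximation of it gives the required map $\fhi$.
Approximability clearly passes to division subrings.
Finally, by Amitsur's construction \cite{Amitsur}, a free skew field over a field of characteristic $0$ embeds in an ultraproduct of division algebras of generic matrices over that field.
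Each of these has finite dimension over its centre.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG}
R.~Ahlswede and P.~G\'acs, \emph{Spreading of sets in product spaces and hypercontraction of the Markov operator}, Ann.\ Probab.\ \textbf{4} (1976), 925--939.

\bibitem{Amitsur}
S.~A.~Amitsur, \emph{Rational identities and applications to algebra and geometry}, J.~Algebra \textbf{3} (1966), 304--359.

\bibitem{AP}
G.~Arzhantseva and L.~P\u{a}unescu, \emph{Linear sofic groups and algebras}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{369} (2017), 2285--2310.

\bibitem{Barthe}
F.~Barthe, \emph{On a reverse form of the Brascamp-Lieb inequality}, Invent.\ Math.\ \textbf{134} (1998), 335--361.

\bibitem{dBP}
M.~de~Borbon and D.~Panov, \emph{The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections}, preprint, 2026. \url{https://arxiv.org/abs/2601.15430}

\bibitem{Chang}
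M.-C.~Chang, \emph{Additive and multiplicative structure in matrix spaces}, Combin.\ Probab.\ Comput.\ \textbf{16} (2007), 219--238.

\bibitem{DGOS}
Z.~Dvir, A.~Garg, R.~Oliveira, and J.~Solymosi, \emph{Rank bounds for design matrices with block entries and geometric applications}, Discrete Anal.\ (2018), Paper No.~5.

\bibitem{DH}
Z.~Dvir and G.~Hu, \emph{Sylvester-Gallai for arrangements of subspaces}, Discrete Comput.\ Geom.\ \textbf{56} (2016), 940--965.

\bibitem{Elek}
G.~Elek, \emph{The amenability and non-amenability of skew fields}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{134} (2006), 637--644.

\bibitem{Elekes}
G.~Elekes, \emph{On the number of sums and products}, Acta Arith.\ \textbf{81} (1997), 365--367.

\bibitem{Forster}
J.~Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J.~Comput.\ System Sci.\ \textbf{65} (2002), 612--625.

\bibitem{FL}
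R.~L.~Frank and E.~H.~Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann.\ of Math.\ (2) \textbf{176} (2012), 349--381.

\bibitem{Hersch}
J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C.~R.\ Acad.\ Sci.\ Paris S\'er.\ A-B \textbf{270} (1970), A1645--A1648.

\bibitem{Klyachko}
A.~A.~Klyachko, \emph{Stable bundles, representation theory and Hermitian operators}, Selecta Math.\ (N.S.) \textbf{4} (1998), 419--445.

\bibitem{KL}
M.~E.~Kroeker and B.~Lund, \emph{Ordinary lines, point degrees, and matroid density}, preprint, 2026. \url{https://arxiv.org/abs/2610.21415}

\bibitem{Lewko}
M.~Lewko, \emph{A Szemer\'edi-Trotter theorem in arbitrary fields}, preprint, 2026. \url{https://arxiv.org/abs/2609.27023}

\bibitem{MX}
C.~Miao and R.~Xie, \emph{The Szemer\'edi-Trotter estimate in finite field with its applications}, preprint, 2026. \url{https://arxiv.org/abs/2609.35190}

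\bibitem{SS}
J.~Solymosi and K.~J.~Swanepoel, \emph{Elementary incidence theorems for complex numbers and quaternions}, SIAM J.\ Discrete Math.\ \textbf{22} (2008), 1145--1148.

\bibitem{STao}
J.~Solymosi and T.~Tao, \emph{An incidence theorem in higher dimensions}, Discrete Comput.\ Geom.\ \textbf{48} (2012), 255--280.

\bibitem{SW}
J.~Solymosi and C.~Wong, \emph{An application of kissing numbers in sum-product estimates}, Acta Math.\ Hungar.\ \textbf{155} (2018), 47--60.

\bibitem{ST}
E.~Szemer\'edi and W.~T.~Trotter, \emph{Extremal problems in discrete geometry}, Combinatorica \textbf{3} (1983), 381--392.

\bibitem{Tao}
T.~Tao, \emph{The sum-product phenomenon in arbitrary rings}, Contrib.\ Discrete Math.\ \textbf{4} (2009), 59--82.

\bibitem{Toth}
C.~D.~T\'oth, \emph{The Szemer\'edi-Trotter theorem in the complex plane}, Combinatorica \textbf{35} (2015), 95--126.

\bibitem{Zahl}
J.~Zahl, \emph{A Szemer\'edi-Trotter type theorem in $\R^4$}, Discrete Comput.\ Geom.\ \textbf{54} (2015), 513--572.

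\end{thebibliography}

\end{document}
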